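\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\OPT}{\operatorname{OPT}}
\setlist[enumerate]{label=(\alph*),itemsep=2pt,topsep=3pt}

\title{Nonuniform Buy-at-Bulk Network Design:\\ A Sublogarithmic Approximation for Edge Costs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In nonuniform buy-at-bulk network design, $h$ terminal pairs must be routed in an undirected graph. Each edge has a buying price, paid once, and an unrelated length, paid by every unit of demand that crosses it. If vertices may also have prices, the problem contains set cover and no ratio $o(\log h)$ is possible unless $\mathrm P=\mathrm{NP}$. With prices only on edges there is no such obstruction, but logarithmic ratios have remained the best known even for a single sink and for uniform costs.

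We give a deterministic polynomial-time $O(\log h\cdot\log\log\log h/\log\log h)$-approximation for the general multicommodity problem with edge prices and arbitrary demands. This is within a factor $O(\log\log\log h)$ of the integrality-gap lower bound of Gholami and Hajiaghayi for the natural LP. The method also gives the same ratio for length-constrained Steiner forest, with length slack $O(\log h/\log\log h)$ for every pair.
\end{abstract}

\section{Introduction}
A link in a network is paid for when it is built, and again whenever it carries traffic. Sharing links reduces the first payment, and using short routes reduces the second. Buy-at-bulk network design is the problem of minimizing their sum.

We consider the undirected nonuniform multicommodity problem with edge costs. Every edge $e$ of a graph $G=(V,E)$ has a \emph{price} $b_e\ge0$ and a \emph{length} $\ell_e\ge0$. There are $h$ \emph{requests} $(s_i,t_i)$ with demands $\delta_i>0$. The task is to choose a subgraph $F$ minimizing
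\[
 \underbrace{b(F)}_{\text{buying cost}}+\underbrace{\sum_{i=1}^h\delta_i\,d_F(s_i,t_i)}_{\text{rental cost}},
\]
where $d_F$ is the shortest-path length in $F$.

Two special cases have long had logarithmic approximations. For a common sink, known as the cost-distance problem, Meyerson, Munagala, and Plotkin~\cite{MMP} obtained $O(\log h)$. For uniform costs, the reduction of Awerbuch and Azar~\cite{AA} and the embedding of Fakcharoenphol, Rao, and Talwar~\cite{FRT} give $O(\log n)$ on $n$ vertices. For the general problem, the subpolynomial ratio of Charikar and Karagiozova~\cite{CK} was improved to $O(\log^4h)$ by Chekuri, Hajiaghayi, Kortsarz, and Salavatipour~\cite{CHKS}.

Gholami and Hajiaghayi~\cite{GH} recently proved the bound $O(\log^2h/(\log\log h)^2)$, in a model that also allows vertex prices. Their arXiv entry has since been retitled \emph{Tight Approximation and LP Integrality Gap}. We have seen only the text of the earlier version. A tight ratio for their model would be of order $\log h$, so we take $O(\log h)$ as the bound to beat.

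The known lower bounds depend on where the prices lie. Vertex prices encode set cover~\cite{KR}, which rules out $o(\log h)$ unless $\mathrm P=\mathrm{NP}$~\cite{DS}. For edge costs, under quasi-polynomial-time complexity assumptions, the known hardness is $\log^{1/2-\varepsilon}n$ in general~\cite{Andrews} and $\Omega(\log\log n)$ for one sink~\cite{CGNS}. The natural flow LP has integrality gap $\Omega(\log h/\log\log h)$ on edge-cost instances~\cite{GH}. None of this decides whether a logarithmic loss is necessary for edge costs. We show that it is not.

\subsection{Main results}
Logarithms are binary, and we assume $h\ge16$. For fewer requests, routing each one separately is a constant approximation.

\begin{theorem}[Buy-at-bulk with edge prices]\label{thm:main}
Undirected nonuniform multicommodity buy-at-bulk with edge prices and arbitrary positive rational demands has a deterministic polynomial-time
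\[
 O\!\left(\frac{\log h\,\log\log\log h}{\log\log h}\right)
\]
approximation algorithm. Moreover, given $B,R>0$ such that some solution has buying cost at most $B$ and rental cost at most $R$, the algorithm finds $F$ with
\[
 b(F)=O\!\left(\frac{\log h\,\log\log\log h}{\log\log h}\right)B,
 \qquad
 \sum_i\delta_i\,d_F(s_i,t_i)=O\!\left(\frac{\log h}{\log\log h}\right)R .
\]
\end{theorem}

To our knowledge this is the first $o(\log h)$ ratio even for cost-distance. Concave piecewise-linear edge costs are represented by parallel edges, one for each linear piece (see~\cite[Section~2]{CHKS} for more general costs). The theorem therefore also improves the ratio for uniform multicommodity buy-at-bulk. Table~\ref{tab} lists the comparison.

\begin{table}[ht]
\centering\small
\begin{tabular}{@{}lll@{}}
\toprule
Result & Setting & Ratio\\
\midrule
Meyerson et al.~\cite{MMP} & Edge prices, one sink & $O(\log h)$\\
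Awerbuch--Azar~\cite{AA,FRT} & Uniform edge costs & $O(\log n)$\\
Chekuri et al.~\cite{CHKS} & Edge and vertex prices & $O(\log^4h)$\\
Gholami--Hajiaghayi~\cite{GH} & Edge and vertex prices & $O(\log^2h/(\log\log h)^2)$\\
\quad revised version & Edge and vertex prices & presumably $O(\log h)$; see text\\
Theorem~\ref{thm:main} & Edge prices & $O(\log h\,\log\log\log h/\log\log h)$\\
\bottomrule
\end{tabular}
\caption{Approximation ratios for undirected buy-at-bulk network design.}\label{tab}
\end{table}

Our proof controls the length of every route, and so it also handles hard length bounds.

\begin{theorem}[Length-constrained Steiner forest]\label{thm:lcsf}
Let bounds $L_1,\dots,L_h>0$ be given, and let $\OPT<\infty$ be the least price of a subgraph that connects each pair $(s_i,t_i)$ within length $L_i$. In deterministic polynomial time one can find $F$ with
\[
 b(F)=O\!\left(\frac{\log h\,\log\log\log h}{\log\log h}\right)\OPT,
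 \qquad
 d_F(s_i,t_i)=O\!\left(\frac{\log h}{\log\log h}\right)L_i\quad\text{for all }i .
\]
\end{theorem}

The natural target, in view of the LP gap, is $O(\log h/\log\log h)$. We reach it for rental cost but miss it by a factor $\log\log\log h$ for buying cost. That factor arises only in Lemma~\ref{lem:round}. Our guarantees are relative to the integral optimum, and we prove no new bound on the gap of the natural LP.

\subsection{Related work}
\paragraph{Centers and girth.}
The closest work is~\cite{GH}. From it we take the ordering of requests by length allowance, the mixed price--length metrics, and the use of separated centers joined by a high-girth graph on a geometric grid of prices. These ideas have roots in online Steiner forest~\cite{AAB,BC} and greedy spanners~\cite{ADDJS}. Repeated aggregation of terminals goes back to~\cite{MRSRRH,MMP}. Lemma~\ref{lem:shares} adapts the analysis of the greedy online algorithm by Awerbuch, Azar, and Bartal~\cite{AAB}. Lemma~\ref{lem:bunch} is the bunch construction of Thorup and Zwick~\cite{TZ}.

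\paragraph{Small components.}
Cutting an optimal tree into components with few terminals, and sampling components from an LP, are established techniques for Steiner tree~\cite{BD,BGRS}. Our components have a slowly growing number of terminals. We optimize over them using color coding~\cite{AYZ} and the Dreyfus--Wagner recursion~\cite{DW}. We use a failed rounding attempt to correct our estimate of the optimum, as in the round-or-cut method~\cite{CFLP}.

\paragraph{Length constraints.}
For a single root, Marathe et al.~\cite{MRSRRH} obtained logarithmic factors for both price and length. Theorem~\ref{thm:lcsf} lowers the two factors simultaneously and allows arbitrary pairs. Hop-constrained embeddings give polylogarithmic bounds for a wider range of problems~\cite{HHZ,CJ,FZ}. In planar graphs, polylogarithmic ratios are possible with length slack $1+\varepsilon$~\cite{HHJK}.

\subsection{Technical overview}
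We give each request a length allowance and group requests by the price of connecting them directly. The price classes have ratio $\rho\approx(\log h)^{1/11}$, so there are $K=\Theta(\log h/\log\log h)$ of them. We aim to spend little more than $B$ per class and to stretch each allowance by $O(K)$.

The basic step reduces the number of centers by a factor $\rho$. Doing this by repeated halving costs $B\log\rho$, which would cancel the gain from having fewer classes. Instead we cover the centers fractionally by small trees, whose LP value is $O(B)$. Ordinary set-cover rounding would again lose $\log\rho$. We sample in two rounds. In the second round a terminal that was missed buys only its share of a tree, which takes it to a terminal that was covered. This lowers the loss to $O(\log\log\rho)$.

For each price scale, this step produces a small set of \emph{portals}. Every terminal has a short path to a portal whose unbought part is cheaper than the scale by a polylogarithmic factor. This slack pays for Thorup--Zwick bunches. They steer each terminal to its own portal, with a stretch that adds over the scales instead of multiplying.

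It remains to connect the portals. A spanner of stretch $O(K)$ may need $\rho$ edges per portal, which is too many to buy in every class. We distinguish two kinds of request. If few portals lie nearby, a spanner with two edges per portal has small stretch, and we can enumerate small groups of requests and optimize over them. If many portals lie nearby, we use the denser spanner. We show that either the portals can first be merged further, or the expense can be charged to edges of the optimum that few other classes charge.

Finally, the correct allowances are unknown. Whenever a step is too expensive, it identifies requests whose allowances are, on average, too small. We raise those allowances and restart.

\paragraph{Organization.}
Section~\ref{sec:model} states the version with allowances and collects elementary tools. Section~\ref{sec:pieces} develops the covering LP and its rounding. Section~\ref{sec:portals} connects terminals to portals, and Section~\ref{sec:connect} connects the portals. Section~\ref{sec:final} proves the main theorems.

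\section{Model and allowances}\label{sec:model}
All data are rational, parallel edges are allowed, and every request is connected in $G$. Put
\[
 \rho=\max\{4,\lceil(\log h)^{1/11}\rceil\},\qquad \lambda=\rho^2,\qquad
 K=\lceil\log_\rho(2h)\rceil,\qquad \gamma=3\lceil\log\log\lambda\rceil .
\]
Then $K=\Theta(\log h/\log\log h)$ and $\gamma=O(\log\log\log h)$, and
\begin{equation}\label{eq:params}
 \rho^{11}=\Theta(\log h),\qquad \rho^{10}=O(K),\qquad K=O(\rho^{11}).
\end{equation}
All implied constants are absolute.

\begin{definition}[Good requests and certificates]
Fix a budget $B>0$ and \emph{allowances} $L_i>0$. Given a subgraph $F^*$ with $b(F^*)\le B$, request $i$ is \emph{good} if $d_{F^*}(s_i,t_i)\le L_i$. A \emph{certificate} is a probability distribution on the requests that, for every such $F^*$, gives the good requests mass at most $1/2$.
\end{definition}

\begin{theorem}[Connect or certify]\label{thm:core}
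Given $B$ and the allowances, a deterministic polynomial-time algorithm returns either a certificate, or a subgraph $F$ with $b(F)=O(K\gamma B)$ and $d_F(s_i,t_i)=O(KL_i)$ for all $i$.
\end{theorem}

Until Section~\ref{sec:final}, $B$ and the allowances are fixed, and $F^*$ is an arbitrary subgraph of price at most $B$, unknown to the algorithm. For a good request, $P_i$ is a shortest $s_i$--$t_i$ path in $F^*$. The algorithm stops as soon as it finds a certificate, and the lemmas describe what it achieves otherwise. We write $F$ for the set of edges bought so far. Prices always mean original prices.

Number the requests so that $L_1\le\dots\le L_h$. Their $2h$ endpoints are \emph{terminals}, regarded as distinct even when they occupy the same vertex, and ordered $s_1,t_1,s_2,t_2,\dots$. The words \emph{earlier} and \emph{later} refer to these orders. A terminal $u$ inherits the attributes of its request, including the allowance $L_u$ and, if it is good, the path $P_u$ oriented away from $u$.

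Given $v,v'$ and $L\ge0$, one can find in polynomial time a $v$--$v'$ path of length at most $L$ whose price is at most twice the least price of such a path~\cite{Hassin,LR}. Let $\kappa_L(v,v')$ be its price, or $\infty$ if there is none. The \emph{direct path} of request $i$ is the one of price $\tau_i=\kappa_{L_i}(s_i,t_i)$.

If some $\tau_i>2B$, then $i$ cannot be good, and the point mass at $i$ is a certificate. Set $\theta_c=\rho^cB/h$. We buy the direct path of every request with $\tau_i\le2\theta_0$, at total price at most $2B$, and discard those requests. Each remaining request has a \emph{class} $c\in\{0,\dots,K-1\}$, defined by
\[
 2\theta_c<\tau_i\le2\theta_{c+1}.
\]
A good request of class $c$ satisfies $b(P_i)>\theta_c$.

View an edge as a segment of measure $b_e$. The \emph{$\theta$-moat} of an oriented path of price at least $\theta$ is its initial portion of measure $\theta$. Two moats \emph{meet} if they share an interior point of an edge of positive price. The next lemma is the only place where we use that prices lie on edges.

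\begin{lemma}[Moats]\label{lem:moats}
Moats in a graph $H$ that pairwise do not meet have total measure at most $b(H)$. If the $\theta$-moat of $P$ meets the $\theta'$-moat of $P'$, then $P\cup P'$ contains a path of price at most $\theta+\theta'$ between their starting vertices.
\end{lemma}
\begin{proof}
The first claim is immediate. For the second, consider the edge in which the moats meet. If both paths enter it from the same end, join them at that end. Otherwise the two moats together cover the edge, and we cross it.
\end{proof}

Let $d_{\theta,L}$ be the shortest-path distance in $G$ under the weights $b_e/\theta+\ell_e/L$. The \emph{$\theta$-net} of a terminal set $S$ is built by scanning $S$ in order and making $u$ a \emph{center} unless an earlier center $v$ has $d_{\theta,L_u}(u,v)\le8$. Thus every $u\in S$ has a center no later than itself, reached by a path of price at most $8\theta$ and length at most $8L_u$.

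\begin{lemma}[Nets]\label{lem:nets}
Let $S$ consist of terminals of class at least $c$, let $\theta\le\theta_c$, and let $N$ be the $\theta$-net of $S$.
\begin{enumerate}
\item The balls $\{x:d_{\theta,L_u}(u,x)\le4\}$, $u\in N$, are pairwise disjoint.
\item The $\theta$-moats of the paths $P_u$ of the good centers pairwise do not meet.
\item Either $|N|\le2B/\theta$, or we obtain a certificate.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $v$ be a center earlier than the center $u$. Since $d_{\theta,L_u}\le d_{\theta,L_v}$, a common point of their balls would give $d_{\theta,L_u}(u,v)\le8$. If their moats met, Lemma~\ref{lem:moats} would give a $u$--$v$ path of price at most $2\theta$ and length at most $2L_u$. Both are impossible. Hence at most $B/\theta$ centers are good. If $|N|>2B/\theta$, the request of a uniformly random center is a certificate.
\end{proof}

\begin{lemma}[Anchors]\label{lem:anchors}
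For every $c\ge0$ there is a set $Z$ of at most $B/\theta_c$ vertices such that $d_{F^*}(x,Z)\le2L_i$ whenever $i$ is good, has class at least $c$, and $x\in P_i$.
\end{lemma}
\begin{proof}
Scan these requests in order, and select $P_i$ if it is vertex-disjoint from all paths selected before. Let $Z$ contain the source of each selected path. Each selected path has price above $\theta_c$, and every $P_i$ shares a vertex with a selected path of length at most $L_i$.
\end{proof}

The \emph{$q$-selection} of a multigraph with ordered edges scans the edges and keeps each one unless it is a loop or its ends are already joined by a path of at most $2q-1$ kept edges. The kept edges contain no cycle of length at most $2q$.

\begin{lemma}[Girth]\label{lem:girth}
An $n$-vertex multigraph with no cycle of length at most $2q$ has at most $n(1+n^{1/q})$ edges. If it has more than $2n$ edges, it has a nonempty subgraph in which the paths of at most $q$ edges from any one vertex reach more than $2^q$ vertices and use more than $2^q$ edges.
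\end{lemma}
\begin{proof}
If there are more than $an$ edges, repeatedly deleting vertices of degree at most $a$ leaves a subgraph of minimum degree above $a$. In it, the nonbacktracking walks of $q$ steps from a fixed vertex are paths with distinct endpoints and distinct last edges. For $a=1+n^{1/q}$ there would be more than $n$ of them. For $a=2$ there are at least $3\cdot2^{q-1}$.
\end{proof}

\section{Covering by small pieces}\label{sec:pieces}
An \emph{embedded forest} is a forest whose nodes are mapped to vertices of $G$ and whose edges are mapped to paths between the corresponding vertices. An edge has the price and length of its path, and buying the edge means buying that path. We use two kinds of small embedded forests.

\subsection{Hub pieces and pair pieces}
Fix a terminal set $U$, a \emph{hub price} $p>0$, and an integer $a\ge1$. A hub is a vertex at which terminals are gathered. Its price accounts for what we shall later spend on it.

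Let $\Lambda=a\min_{u\in U}L_u$. Let $D$ consist of $0$ and the numbers $\Lambda(1+1/\lambda)^t$, for integers $t\ge0$, that are at most $6a\max_{u\in U}L_u$. Form a digraph on $V\times D$ with one additional sink for each $u\in U$. For $d\le d'$, an arc from $(v,d)$ to $(v',d')$ represents the path of price $\kappa_{d'-d}(v,v')$, if that path exists. For $d\le6aL_u$, a free arc leads from $(u,d)$ to the sink of $u$. This digraph has polynomial size.

\begin{definition}[Hub piece]
A \emph{hub piece} for $(U,p,a)$ is an out-tree in this digraph that is rooted at a node $(v,0)$ and contains at most $\lambda$ sinks. It \emph{covers} the terminals of these sinks. Its price is $p$ plus the price of its arcs.
\end{definition}

A hub piece is thus an embedded tree in which each covered terminal $u$ is within length $6aL_u$ of the root. Every terminal alone is covered by a hub piece of price $p$.

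\begin{lemma}[Hub pieces from the optimum]\label{lem:witness}
If $U'\subseteq U$ and $Z\subseteq V$ satisfy $d_{F^*}(u,Z)\le aL_u$ for all $u\in U'$, then $U'$ can be covered by hub pieces of total price at most $2B+p\,(|Z|+2|U|/\lambda)$.
\end{lemma}
\begin{proof}
Take a shortest-path forest in $F^*$ rooted at $Z$, and hang each terminal of $U'$ from its vertex as a separate leaf. Repeatedly choose a deepest vertex with at least $\lambda/2$ remaining terminals below it. Each of its child branches has fewer than $\lambda/2$, so we can cut off a union of branches with between $\lambda/2$ and $\lambda$ terminals. Together with what is left at the roots, this gives at most $|Z|+2|U|/\lambda$ edge-disjoint subtrees. In each of them a terminal $u$ has depth at most $aL_u$.

In one subtree, return the terminals to their vertices, delete branches without terminals, and suppress nonroot vertices that have one child and no terminal. Every root-to-terminal path now has at most $\lambda$ edges. Label the root $0$. Label each child by the least number $\Lambda(1+1/\lambda)^t$, $t\ge0$, that is at least its parent's label plus the length of the edge between them. By induction, the label of $u$ is at most $(1+1/\lambda)^\lambda(\Lambda+aL_u)<6aL_u$. The labels define a hub piece whose arcs have at most twice the price of the subtree.
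\end{proof}

\begin{definition}[Pair piece]
A \emph{pair piece} for a set $I$ of at most $\lambda$ requests is an embedded forest on at most $4\lambda$ nodes in which, for every $i\in I$, a node at $s_i$ is joined to a node at $t_i$ by edges of length at most $\lambda L_i$ each. It covers these requests and their terminals. Its price is the total price of its edges.
\end{definition}

\begin{lemma}[Computing a pair piece]\label{lem:pair}
Given $I$, we can compute in polynomial time a pair piece $Q(I)$ whose price is at most $2b(H)$ for every subgraph $H$ that connects each $i\in I$ within length $L_i$.
\end{lemma}
\begin{proof}
Scan the connecting paths in $H$ in request order, keeping each edge that does not close a cycle. The $s_i$--$t_i$ path of the resulting forest uses only edges from the paths of requests $j\le i$, so its length is at most $\lambda L_i$. Delete edges used by no request and isolated vertices without terminals, and suppress degree-two vertices without terminals. This gives a pair piece of price at most $b(H)$.

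To compute a piece, enumerate the $\lambda^{O(\lambda)}$ forests on at most $4\lambda$ nodes together with placements of the terminals that connect each pair. Give each used edge the length bound $\lambda\min L_i$, over the requests using it. Dynamic programming on the forest finds the map into $V$ that minimizes the sum of the corresponding values of $\kappa$. By \eqref{eq:params}, $\lambda^{O(\lambda)}$ is polynomial in $h$.
\end{proof}

\subsection{The covering LP}
Let the available pieces be all hub pieces for $(U,p,a)$ and, possibly, an explicit list of pair pieces. Write $c(Q)$ for the price of $Q$. The \emph{covering LP} is
\[
 \min\sum_Qc(Q)x_Q\qquad\text{subject to}\qquad
 \sum_{Q\text{ covers }u}x_Q\ge1\quad(u\in U),\qquad x\ge0 .
\]

\begin{lemma}[Solving and testing the LP]\label{lem:lp}
An optimal solution of polynomial support can be found in polynomial time. It uses only hub pieces of price at most $\lambda p$. Suppose that, for every $F^*$, the good terminals of $U$ can be covered by pieces of total price at most a known number $X$. Then either the LP value is at most $2X$, or we obtain a certificate. The same holds for a sum of several covering LPs.
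\end{lemma}
\begin{proof}
The dual maximizes $\sum_uy_u$ subject to $y\ge0$ and $\sum_{u\text{ covered by }Q}y_u\le c(Q)$. By the ellipsoid method~\cite{GLS}, it suffices to find a hub piece minimizing $c(Q)-\sum_{u\text{ covered by }Q}y_u$.

One can construct deterministically $2^{O(\lambda)}\log h$ colorings of $U$ with $\lambda$ colors such that every set of at most $\lambda$ terminals receives distinct colors in one of them~\cite{AYZ}. Fix a coloring, and let $\operatorname{dist}$ denote least price in the digraph. For a node $x$ and a color $k$, let $f(x,\{k\})$ be the minimum of $\operatorname{dist}(x,\text{sink of }u)-y_u$ over terminals $u$ of color $k$. For larger color sets $J$, put
\[
 f(x,J)=\min_{x',\ \emptyset\ne J'\subsetneq J}
 \bigl(\operatorname{dist}(x,x')+f(x',J')+f(x',J\setminus J')\bigr).
\]
As in~\cite{DW}, $f(x,J)$ is the least value of arc price minus dual weight over out-trees rooted at $x$ with exactly one sink of each color in $J$. This solves the separation problem in polynomial time.

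A hub piece of price above $\lambda p$ can be replaced by cheaper singletons, so no optimum uses it. Finally, dual feasibility shows that an optimal $y$ has weight at most $X$ on the good terminals. If its total weight exceeds $2X$, normalizing it gives a certificate. For a sum of LPs, add the dual solutions.
\end{proof}

\subsection{Rounding in two rounds}
\begin{lemma}[Shares]\label{lem:shares}
Let $T_1,\dots,T_k$, with $k\le\lambda$, be paths in a graph $H$ with edge prices, and let $T_i$ have ends $v_i,v_i'$. We can compute edge sets $E_i\subseteq T_1\cup\dots\cup T_i$ with
\[
 \sum_ib(E_i)=O(\log^2\lambda)\,b(H)
\]
such that $E_i$, together with the virtual edges $v_jv_j'$ for $j<i$, connects $v_i$ to $v_i'$.
\end{lemma}
\begin{proof}
Give the virtual edges price zero, and let $E_i$ be the real edges of a cheapest such connection. Fix $\sigma>0$, and put
\[
 I=\{i:b(E_i)>\sigma\},\qquad q=\lceil\log(2\lambda)\rceil,\qquad \theta=\sigma/(8q).
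\]
For $i\in I$ we have $b(T_i)>\sigma$, so $T_i$ has a $\theta$-moat at each end. Scan these ends in order of $i$, and select an end if its moat meets no moat selected before. By Lemma~\ref{lem:moats}, at most $b(H)/\theta$ ends are selected, and each end of $T_i$ is joined to a selected end at price at most $2\theta$ within $T_1\cup\dots\cup T_i$.

Form a multigraph on the selected ends with one edge for each $i\in I$. Suppose it has a cycle of length at most $2q$, and let $i$ be the last edge of that cycle. Going around the cycle connects $v_i$ to $v_i'$ using earlier virtual edges and at most $4q$ of the joining paths. The price is at most $8q\theta=\sigma$, contradicting $i\in I$. The multigraph has at most $2\lambda\le2^q$ vertices, so Lemma~\ref{lem:girth} gives $|I|\le2b(H)/\theta=16q\,b(H)/\sigma$. Hence the $t$-th largest $b(E_i)$ is at most $16q\,b(H)/t$. Sum over $t\le\lambda$.
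\end{proof}

\begin{lemma}[Two-round rounding]\label{lem:round}
The following can be done in deterministic polynomial time.
\begin{enumerate}
\item Suppose $U$ has a given fractional cover of value $X$ by hub pieces for $(U,p,a)$, each of price at most $\lambda p$. We can buy edges $F'$ and open hubs $Y$ with
\[
 b(F')+p|Y|=O(\gamma X+p|U|/\lambda),
\]
so that each $u\in U$ is attached to a hub by a walk in $F'$ of length at most $18aL_u$ and price at most $2\lambda p$.
\item Suppose a request set $I$ has a given fractional cover of value $X$ by pair pieces, and $\tau_i\le p$ for all $i\in I$. We can buy edges $F'$ with $b(F')=O(\gamma X+p|I|/\lambda)$ and $d_{F'}(s_i,t_i)=O(\lambda^3L_i)$ for all $i\in I$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call the terminals in (a), or the requests in (b), \emph{elements}. In (a), extend each piece by a dummy leaf $o$ joined to its root by an edge of price $p$. Buying this edge means opening a hub at the root. The path of an element is its tree path to $o$. In (b), the path of an element is the forest path between its terminals. Apply Lemma~\ref{lem:shares} in every piece, with its elements in order, and call $E_i$ the \emph{share} of element $i$ in that piece.

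Make the following independent random choices.
\begin{enumerate}[label=\arabic*.]
\item Buy each piece $Q$ with probability $\min\{1,\gamma x_Q\}$. An element covered by none of these pieces is \emph{missed}.
\item Select each piece $Q$ with probability $\min\{1,\lceil\log\lambda\rceil x_Q\}$. In each selected piece, buy the shares of all missed elements.
\end{enumerate}
If an element lies in no piece chosen in either round, open a hub at it in (a), or buy its direct path in (b).

An element is missed with probability at most $e^{-\gamma}\le\log^{-3}\lambda$. The expected cost of the first round is at most $\gamma X$. That of the second is at most
\[
 \lceil\log\lambda\rceil\cdot\log^{-3}\lambda\cdot O(\log^2\lambda)\,X=O(X).
\]
An element reaches the final step with probability at most $1/\lambda$, and then costs at most $p$. The total charged cost is a sum of polynomially many products of independent indicators and their complements. The method of conditional expectations therefore finds an outcome of at most the expected cost.

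It remains to check the routes of a missed element in a selected piece. In (a), its share connects the terminal $u$ to $o$ or to an earlier terminal of the piece. If that terminal was also missed, we repeat. So the bought edges of this tree connect $u$ to $o$, or to an earlier terminal $v$ that was covered in the first round. The unique tree path to that destination has length at most $12aL_u$. From $v$, a hub is within a further $6aL_v\le6aL_u$. The walk lies in at most two pieces, so its price is at most $2\lambda p$.

In (b), induction on $i$ shows that $s_i$ and $t_i$ are connected by bought edges on the forest paths of requests $j\le i$, together with virtual edges for earlier requests of the piece that were covered in the first round. A simple such connection has at most $4\lambda$ real edges, each of length at most $\lambda L_i$. It has at most $\lambda$ virtual edges, each realized by a bought route of length at most $4\lambda^2L_i$.
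\end{proof}

\section{Portals}\label{sec:portals}
\subsection{Constructing the portals}
Put $M=\rho^{35}$.

\begin{lemma}[Portals and arms]\label{lem:portals}
For each $j\in\{0,\dots,K-1\}$, after buying edges of price $O(\gamma B)$, we obtain a set $Z_j$ of at most $2B/\theta_j$ vertices, called \emph{portals}, with the following property. Every terminal $u$ of class at least $j$ has a walk to a portal $z_j(u)\in Z_j$, called its \emph{level-$j$ arm}, of length $O(L_u)$ and price $O(\lambda\theta_j)$, whose unbought edges have price at most $8\theta_j/M$.
\end{lemma}
\begin{proof}
For $t=0,\dots,35$, let $N^t$ be the $\rho^{t-35}\theta_j$-net of the terminals of class at least $j$. Let $Z_j$ be the set of vertices of $N^{35}$. Its size is bounded by Lemma~\ref{lem:nets}.

Fix $t<35$ and consider the covering LP with $U=N^t$, $p=\rho^{t-34}\theta_j\le\theta_j$, and $a=2$. Lemma~\ref{lem:nets} gives $p|U|\le2\rho B$. By Lemmas~\ref{lem:anchors} and~\ref{lem:witness}, the good terminals can be covered at price at most
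\[
 2B+p\,(B/\theta_j+2|U|/\lambda)\le4B .
\]
Lemmas~\ref{lem:lp} and~\ref{lem:round} then attach $U$ to $O(\gamma B/p)$ hubs at price $O(\gamma B)$.

For each hub in use, take the earliest terminal attached to it, and buy the path from that terminal to its center in $N^{t+1}$. This costs at most $8p$ per hub. Every $v\in N^t$ now has a bought walk, through its hub, to a member of $N^{t+1}$ no later than $v$. The walk has length $O(L_v)$ and price $O(\lambda p)$.

The arm of $u$ is the path to its center in $N^0$, of price at most $8\theta_j/M$, followed by $35$ of these walks.
\end{proof}

\subsection{Reaching the assigned portal}
There may be too many terminals to buy all their arms. We connect them to their portals indirectly.

\begin{lemma}[Thorup--Zwick bunches]\label{lem:bunch}
Let $\Gamma$ be a graph with positive edge lengths, at most $\rho^{2K}$ vertices, and vertex weights $\omega\ge0$. We can compute vertex sets $\beta(x)$, each contained in the component of $x$, such that:
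\begin{enumerate}
\item if $w\in\beta(x)$ and $y$ lies on a shortest $x$--$w$ path, then $w\in\beta(y)$;
\item for every nonempty vertex set $S$ with pairwise distances at most $\Delta$, we can find $w\in\bigcap_{x\in S}\beta(x)$ within distance $(2K+1)\Delta$ of every member of $S$;
\item $\sum_x\omega(x)|\beta(x)|\le(2K+1)\rho\sum_x\omega(x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Give the vertices independent ranks in $\{0,\dots,2K\}$, with rank at least $q$ having probability $\rho^{-q}$. Put $w$ in $\beta(x)$ if it is in the component of $x$ and no vertex $w'$ of higher rank has $d_\Gamma(x,w')\le d_\Gamma(x,w)$. The triangle inequality gives (a).

For (b), start with any $w\in S$. While $w\notin\beta(x)$ for some $x\in S$, replace $w$ by a vertex of higher rank that is no farther from $x$. Each replacement increases the largest distance to a member of $S$ by at most $\Delta$, and there are at most $2K$ replacements.

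For $q<2K$, list the vertices of rank at least $q$ by distance from $x$. The rank-$q$ members of $\beta(x)$ precede the first vertex of higher rank, so their expected number is at most $\rho$. The expected number of vertices of rank $2K$ is at most one. Thus (c) holds in expectation. Given the rank of $w$, the event $w\in\beta(x)$ is an intersection of independent events, so conditional expectations can be computed and the ranks fixed deterministically.
\end{proof}

\begin{lemma}[Terminals reach their portals]\label{lem:reach}
At additional price $O(B)$ in total, we can ensure $d_F(u,z_c(u))=O(KL_u)$ for every class $c$ and every terminal $u$ of class $c$.
\end{lemma}
\begin{proof}
Buy all level-$0$ arms, at price at most $2h\cdot8\theta_0/M=O(B)$. This settles class $0$. Fix $c\ge1$, and consider only terminals of class $c$.

Let $\Gamma$ have vertices $(j,z)$ for $j\le c$ and $z\in Z_j$. There are at most $2hK\le\rho^{2K}$ of them. Call $(c,z)$ a \emph{top} vertex. For each terminal $u$ and each $j<c$, join $(j,z_j(u))$ to $(c,z_c(u))$ by an edge of length $L_u$. We can realize this edge in $G$, with length $O(L_u)$, by buying two arms of $u$ at additional price $O(\theta_c/M)$.

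Apply Lemma~\ref{lem:bunch} with $\omega(j,z)=\theta_{j+1}/M$. The vertices $(j,z_j(u))$, $j\le c$, have pairwise distances at most $2L_u$. So $u$ receives a \emph{label} $w(u)$ that lies in all their bunches and is within distance $O(KL_u)$ of them. Make two kinds of purchase.
\begin{enumerate}[label=\arabic*.]
\item For each top vertex $x$ and each $w\in\beta(x)$, realize the first two edges of a shortest $x$--$w$ path in $\Gamma$, or the whole path if it has fewer.
\item For each $(j,z)$ with $j<c$ and each $w\in\beta(j,z)$, take the earliest terminal $u$ with $z_j(u)=z$ and $w(u)=w$, if there is one. Buy its arms of levels $j$ and $j+1$.
\end{enumerate}
Each purchase for a vertex $x$ costs $O(\omega(x))$, and $\sum_x\omega(x)\le2K\rho B/M$. The total over all classes is therefore $O(K^3\rho^2B/M)$, which is $O(B)$ by \eqref{eq:params}.

Paths in $\Gamma$ alternate between top vertices and other vertices. By Lemma~\ref{lem:bunch}(a), the purchases of the first kind connect the portal of each top vertex $x$ to the portal of each $w\in\beta(x)$ within length $O(d_\Gamma(x,w))$.

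Now let $u$ have label $w$. Follow its level-$0$ arm. Suppose we have reached $z_j(v)$, where $j<c$ and $v$ is a terminal with label $w$ that is no later than $u$. A purchase of the second kind takes us to $z_{j+1}(v')$, where $v'$ has label $w$ and is no later than $v$. This step has length $O(L_u)$. After $c$ steps we are at $z_c(v)$ for some such terminal $v$. Both $z_c(v)$ and $z_c(u)$ are within bought distance $O(KL_u)$ of the portal of $w$, which completes the route.
\end{proof}

\section{Connecting the portals}\label{sec:connect}
For a request $i$ of class $c$, write $d_i=d_{\theta_c,L_i}$. The direct paths and arms show that, for requests $j\le i$ of class $c$,
\begin{equation}\label{eq:close}
 s_j,\ t_j,\ z_c(s_j),\ z_c(t_j)\ \text{ are pairwise within $d_i$-distance }O(\rho^2).
\end{equation}
Put
\[
 m=\rho^3,\qquad W=\rho^{m+2},\qquad g=2\lceil\log W\rceil=O(\rho^4),\qquad r=C g\rho^3,
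\]
where $C$ is a sufficiently large absolute constant. Thus $2^g\ge W^2$, and $r$ exceeds each of the distances $O(g\rho^3)$ that occur in Section~\ref{sec:tame}. The constants in those distances do not depend on $C$.

\begin{definition}[Tame and wild requests]
A request $i$ of class $c$ is \emph{tame} if at most $W$ portals of $Z_c$ lie within $d_i$-distance $r$ of $s_i$. Otherwise it is \emph{wild}.
\end{definition}

\subsection{Tame requests}\label{sec:tame}
Fix a class $c$. Regard each tame request $i$ of this class as an edge between $z_c(s_i)$ and $z_c(t_i)$. Let $A$ be the $g$-selection of this multigraph. For $i\in A$, let $A_i$ consist of the requests of $A$ whose two portals both lie within $d_i$-distance $r$ of $s_i$. Since $A$ has no parallel edges and $i$ is tame,
\begin{equation}\label{eq:Ai}
 |A_i|\le W^2 .
\end{equation}

\begin{lemma}[Few selected requests]\label{lem:thin}
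We have $|A|\le2|Z_c|\le4B/\theta_c$.
\end{lemma}
\begin{proof}
Otherwise take the subgraph given by Lemma~\ref{lem:girth}, and let $i$ be its latest request. More than $2^g\ge W$ portals lie within $g$ edges of $z_c(s_i)$ in this subgraph. By \eqref{eq:close}, they are within $d_i$-distance $O(g\rho^2)\le r$ of $s_i$. This contradicts the tameness of $i$.
\end{proof}

Consider the covering LP on the terminals of $A$, with hub price $p=\theta_{c+1}$ and $a=2\lambda$. Include the pair piece $Q(I)$ for every $i\in A$ and every $I\subseteq A_i$ with $|I|\le\lambda$. By \eqref{eq:Ai} and \eqref{eq:params}, there are at most $h(W^2+1)^\lambda=h\,2^{O(\rho^6)}$ pair pieces, a polynomial number.

\begin{lemma}[A cheap cover]\label{lem:tame-cover}
The good terminals in this LP can be covered at price $O(B)$.
\end{lemma}
\begin{proof}
Call two good requests of $A$ adjacent if their paths in $F^*$ share a vertex. Let $J_i$ be the connected component of $i$ among the good requests $j\le i$ of $A$. Call $i$ \emph{small} if $|J_i|\le\lambda$, and \emph{large} otherwise.

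If $j<i$ and a path of $J_j$ shares a vertex with a path of $J_i$, then $J_j\subseteq J_i$. So, among the sets $J_i$ of small requests, the inclusion-maximal ones have vertex-disjoint path unions $H_i\subseteq F^*$. They contain all small requests.

If $b(H_i)\le\lambda\theta_{c+1}$, every terminal of $J_i$ is within $d_i$-distance $\lambda\rho+\lambda$ of $s_i$. By \eqref{eq:close}, $J_i\subseteq A_i$, so $Q(J_i)$ is available and has price at most $2b(H_i)$. If $b(H_i)>\lambda\theta_{c+1}$, use the pieces $Q(\{j\})$ for $j\in J_i$. Each has price at most $2\tau_j\le4\theta_{c+1}$, so together they cost at most $4b(H_i)$. Thus the small requests are covered at price at most $4B$.

For each large $i$, choose a connected set $D_i\subseteq J_i$ of exactly $\lambda$ requests containing $i$. Scan the large requests in order, selecting $D_i$ if it is disjoint from the sets selected before. Let $Z$ contain $s_i$ for each selected $D_i$. Then $|Z|\le|A|/\lambda$. Every large $i$ has $D_i\cap D_j\ne\emptyset$ for some selected $D_j$ with $j\le i$. Hence both its terminals are within $F^*$-distance $2\lambda L_i$ of $Z$. Lemma~\ref{lem:witness} covers them at price at most $2B+5p|A|/\lambda$, which is $O(B)$ by Lemma~\ref{lem:thin}.
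\end{proof}

\begin{lemma}[Serving tame requests]\label{lem:tame}
At additional price $O(\gamma B)$, we can ensure $d_F(z_c(s_i),z_c(t_i))=O(KL_i)$ for every tame request $i$ of class $c$.
\end{lemma}
\begin{proof}
By Lemmas~\ref{lem:lp} and~\ref{lem:tame-cover}, we obtain a fractional cover of value $O(B)$. Let $A'\subseteq A$ be the requests that are covered to extent at least $1/2$ by pair pieces. Both terminals of every request in $A''=A\setminus A'$ are covered to extent at least $1/2$ by hub pieces. Double the fractional solution, and apply Lemma~\ref{lem:round}(b) to $A'$ and Lemma~\ref{lem:round}(a) to the terminals of $A''$, ignoring all other elements of the pieces.

Since $\theta_{c+1}|A|/\lambda=O(B)$, this costs $O(\gamma B)$ and opens $O(\gamma B/\theta_{c+1})$ hubs. Each request of $A'$ gets a route of length $O(\lambda^3L_i)=O(\rho^6L_i)$. Each terminal $u$ of $A''$ is attached to a hub by a walk of length $O(\lambda L_u)$ and price at most $2\rho^3\theta_c$.

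Regard the requests of $A''$ as edges between their hubs, and take the $g$-selection. We claim that it has at most two edges per hub. Otherwise, take the subgraph given by Lemma~\ref{lem:girth} and its latest request $i$. More than $2^g\ge W^2$ requests lie on paths of at most $g$ edges from the hub of $s_i$. Each edge spans $d_i$-distance $O(\rho^3)$. By \eqref{eq:close}, the portals of all these requests are within $d_i$-distance $O(g\rho^3)\le r$ of $s_i$, contradicting \eqref{eq:Ai}.

Buy the direct paths of the selected requests, at total price $O(\gamma B)$. The hubs of any $i\in A''$ are joined by at most $2g-1$ selected requests no later than $i$. So $i$ has a route of length $O(g\lambda L_i)=O(\rho^6L_i)$.

Finally, buy the level-$c$ arms of all requests of $A$, at price $O(B)$. The portals of any tame request $i$ of class $c$ are joined by at most $2g-1$ requests of $A$ no later than $i$. Their bought distance is therefore $O(g\rho^6L_i)=O(\rho^{10}L_i)$, which is $O(KL_i)$ by \eqref{eq:params}.
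\end{proof}

\subsection{Wild requests}
For each class $c$, let $N_c$ be the $\theta_c$-net of the terminals of its wild requests.

\begin{definition}[Exposed centers]
A good center $u\in N_c$ is \emph{exposed} if $P_u$ shares no vertex with the path $P_j$ of any good request $j$ that has class at least $c+2$ and allowance $L_j\le2L_u$. Let $N_c^{\mathrm{ex}}$ be the set of exposed centers of $N_c$.
\end{definition}

A center that is not exposed can travel along a more expensive request to reach one of a few hubs. The next lemma bounds the other centers, over all classes together.

\begin{lemma}[Few exposed centers]\label{lem:exposed}
We have $\sum_c\theta_c|N_c^{\mathrm{ex}}|=O(KB/\rho^2)$.
\end{lemma}
\begin{proof}
Call $u\in N_c$ \emph{crowded} if the ball $\{x:d_{\theta_c,L_u}(u,x)\le4\}$ contains more than $W$ portals of $Z_j$ for some $j$ with $\max\{0,c-m\}\le j\le c$. These balls are disjoint by Lemma~\ref{lem:nets}. So the number of crowded centers in $N_c$ is at most
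\[
 \sum_{j=\max\{0,c-m\}}^{c}\frac{|Z_j|}{W}\le\frac{4B\rho^m}{W\theta_c}=\frac{4B}{\rho^2\theta_c}.
\]
The crowded centers contribute at most $4KB/\rho^2$ to the sum.

Give each uncrowded $u\in N_c^{\mathrm{ex}}$ the $\theta_c$-moat of $P_u$. Fix an interior point of a positive-price edge of $F^*$, and a window of $m$ consecutive classes. Put $t=\lceil\log(r+1)\rceil$. We claim that at most $2t$ of the moats from this window contain the point.

Suppose that the moats of $u_0,\dots,u_{2t}$ contain it. By Lemma~\ref{lem:nets}(b), their classes are distinct, say $c_0<\dots<c_{2t}$. Their paths share an edge, and $c_{k+2}\ge c_k+2$. Since $u_k$ is exposed, $L_{u_{k+2}}>2L_{u_k}$. Therefore
\[
 L_{u_{2t}}\ge2^tL_{u_0}\qquad\text{and}\qquad\theta_{c_{2t}}\ge2^t\theta_{c_0}.
\]
Let $i$ be the request of $u_0$, and let $d'$ be the mixed distance with parameters $\theta_{c_{2t}}$ and $L_{u_{2t}}$. Then $d'\le2^{-t}d_i$. Lemma~\ref{lem:moats} gives a path between $u_{2t}$ and $u_0$ of price at most $\theta_{c_{2t}}+\theta_{c_0}$ and length at most $L_{u_{2t}}+L_{u_0}$. Thus $d'(u_{2t},u_0)\le2+2\cdot2^{-t}$.

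Request $i$ is wild, and $d_i(s_i,t_i)\le2\rho+1\le r$. So more than $W$ portals of $Z_{c_0}$ lie within $d_i$-distance $2r$ of $u_0$. Their $d'$-distance from $u_{2t}$ is at most $2+(2+2r)2^{-t}\le4$. Hence $u_{2t}$ is crowded, a contradiction.

There are $\lceil K/m\rceil=O(K/\rho^3)$ windows, and $t=O(\rho)$. Each such point of $F^*$ therefore lies in $O(K/\rho^2)$ moats. The total measure of the moats is $O(KB/\rho^2)$, as required.
\end{proof}

\begin{lemma}[Serving wild requests]\label{lem:wild}
At additional price $O(K\gamma B)$ in total, we can ensure $d_F(z_c(s_i),z_c(t_i))=O(KL_i)$ for every class $c$ and every wild request $i$ of class $c$.
\end{lemma}
\begin{proof}
For class $c$, consider the covering LP on $N_c$ with hub price $\theta_{c+2}=\lambda\theta_c$ and $a=5$. Let $Z$ consist of the anchors given by Lemma~\ref{lem:anchors} for class $c+2$, together with the exposed centers of $N_c$. A good center $u$ that is not exposed is within $F^*$-distance $L_u+2\cdot2L_u$ of an anchor. By Lemmas~\ref{lem:witness} and~\ref{lem:nets}, the good centers can be covered at price at most
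\[
 2B+\theta_{c+2}\left(\frac{B}{\theta_{c+2}}+|N_c^{\mathrm{ex}}|+\frac{4B}{\lambda\theta_c}\right)
 =7B+\rho^2\theta_c|N_c^{\mathrm{ex}}| .
\]
By Lemma~\ref{lem:exposed}, these prices sum to $O(KB)$. Apply Lemma~\ref{lem:lp} to the sum of the LPs, and then Lemma~\ref{lem:round}(a) to each. At total price $O(K\gamma B)$, every $u\in N_c$ is attached within length $O(L_u)$ to a hub in a set $Y_c$, where
\begin{equation}\label{eq:hubs}
 \sum_c\theta_{c+2}|Y_c|=O(K\gamma B).
\end{equation}
Discarding unused hubs, we may assume $|Y_c|\le2h$.

For each portal $z\in Z_c$ used by a wild terminal of class $c$, take the earliest such terminal. Buy its level-$c$ arm and the path to its center in $N_c$, and assign $z$ to the hub of that center. This costs $O(\theta_c|Z_c|)=O(B)$ per class. For every wild terminal $u$ of class $c$, the portal $z_c(u)$ is now within bought distance $O(L_u)$ of its hub.

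Regard each wild request of class $c$ as an edge between the hubs of its two portals, and take the $K$-selection. Since $(2h)^{1/K}\le\rho$, Lemma~\ref{lem:girth} bounds its size by $(1+\rho)|Y_c|$. For each selected request, buy its direct path and its two level-$c$ arms, at price $O(\theta_{c+1})$. By \eqref{eq:hubs}, the total over all classes is $O(K\gamma B)$.

A selected request $j$ now joins its two hubs within length $O(L_j)$. The hubs of any wild request $i$ are joined by at most $2K-1$ selected requests no later than $i$. This gives the stated distance.
\end{proof}

\section{Choosing the allowances and completing the proofs}\label{sec:final}
\begin{proof}[Proof of Theorem~\ref{thm:core}]
Buy the cheap direct paths as in Section~\ref{sec:model}. Apply Lemma~\ref{lem:portals} at every level, then Lemma~\ref{lem:reach}, then Lemma~\ref{lem:tame} in every class, and finally Lemma~\ref{lem:wild}. If a net is too large or an LP value exceeds twice its stated bound, return the resulting certificate. The bounds being tested are explicit and hold for every $F^*$.

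Otherwise the total price is $O(K\gamma B)$. A request $i$ of class $c$ travels from $s_i$ to $z_c(s_i)$, then to $z_c(t_i)$, and then to $t_i$. Each of the three parts has length $O(KL_i)$.

The algorithm solves $O(K)$ covering LPs, each in polynomial time. Their coefficients are formed from the input, $B$, the allowances, and the parameters, and never from earlier LP solutions. So all numbers have polynomial encoding length.
\end{proof}

\begin{lemma}[Raising the allowances]\label{lem:raise}
Suppose some subgraph $F^*$ has buying cost at most $B$ and rental cost at most $R$, where $B,R>0$. Within $2h+1$ calls to the algorithm of Theorem~\ref{thm:core}, we obtain a subgraph with buying cost $O(K\gamma B)$ and rental cost $O(KR)$.
\end{lemma}
\begin{proof}
Maintain numbers $R_i$, initially $R/h$, and call the algorithm with $L_i=R_i/\delta_i$. If it returns a certificate $\pi$, add $\lceil h\pi_i\rceil R/h^2$ to each $R_i$ and start again with no edges bought. The increment of $R_i$ lies between $\pi_iR/h$ and $R/h$, and the increments sum to at most $2R/h$. Every $R_i$ remains an integer multiple of $R/h^2$.

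Let $R_i^*=\delta_id_{F^*}(s_i,t_i)$, and put
\[
 \Phi=\sum_i\min\{R_i,\ R_i^*+R/h\}.
\]
Initially $\Phi=R$, and always $\Phi\le2R$. A request that is not good has $R_i<R_i^*$, so its whole increment is added to $\Phi$. These requests have mass at least $1/2$, so each certificate raises $\Phi$ by at least $R/(2h)$.

There are therefore at most $2h$ certificates. The successful call has $\sum_i\delta_iL_i\le5R$, and its output has rental cost $O(KR)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The statement with separate budgets is Lemma~\ref{lem:raise}. For the approximation ratio, find for each $i$ a shortest $s_i$--$t_i$ path under the weights $b_e+\delta_i\ell_e$, and let $\Delta$ be the largest weight of these paths. Then $\Delta\le\OPT\le h\Delta$. If $\Delta=0$, their union is optimal.

Otherwise run the procedure of Lemma~\ref{lem:raise} with $B=R=2^t\Delta$ for $t=0,\dots,\lceil\log h\rceil$, abandoning a run after $2h+1$ calls. Return the cheapest solution found. One run has $\OPT\le B\le2\OPT$, and it yields total cost $O(K\gamma)\OPT$.
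\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lcsf}]
Use the given bounds as allowances, and let $\tau=\max_i\tau_i$. Then $\tau/2\le\OPT\le h\tau$. If $\tau=0$, buy the direct paths. Otherwise apply Theorem~\ref{thm:core} with $B=\tau/2,\tau,2\tau,\dots$ until it returns a subgraph. No certificate exists when $B\ge\OPT$, since every request is good for an optimal subgraph. Hence the successful call has $B\le2\OPT$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AYZ} N.~Alon, R.~Yuster, and U.~Zwick. Color-coding. \emph{J. ACM} 42, 1995.
\bibitem{ADDJS} I.~Alth\"ofer, G.~Das, D.~Dobkin, D.~Joseph, and J.~Soares. On sparse spanners of weighted graphs. \emph{Discrete Comput. Geom.} 9, 1993.
\bibitem{Andrews} M.~Andrews. Hardness of buy-at-bulk network design. \emph{FOCS}, 2004.
\bibitem{AA} B.~Awerbuch and Y.~Azar. Buy-at-bulk network design. \emph{FOCS}, 1997.
\bibitem{AAB} B.~Awerbuch, Y.~Azar, and Y.~Bartal. On-line generalized Steiner problem. \emph{Theoret. Comput. Sci.} 324, 2004.
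\bibitem{BC} P.~Berman and C.~Coulston. On-line algorithms for Steiner tree problems. \emph{STOC}, 1997.
\bibitem{BD} A.~Borchers and D.-Z.~Du. The $k$-Steiner ratio in graphs. \emph{SIAM J. Comput.} 26, 1997.
\bibitem{BGRS} J.~Byrka, F.~Grandoni, T.~Rothvo\ss, and L.~Sanit\`a. Steiner tree approximation via iterative randomized rounding. \emph{J. ACM} 60, 2013.
\bibitem{CFLP} R.~Carr, L.~Fleischer, V.~Leung, and C.~Phillips. Strengthening integrality gaps for capacitated network design and covering problems. \emph{SODA}, 2000.
\bibitem{CK} M.~Charikar and A.~Karagiozova. On non-uniform multicommodity buy-at-bulk network design. \emph{STOC}, 2005.
\bibitem{CHKS} C.~Chekuri, M.~Hajiaghayi, G.~Kortsarz, and M.~Salavatipour. Approximation algorithms for nonuniform buy-at-bulk network design. \emph{SIAM J. Comput.} 39, 2010.
\bibitem{CJ} C.~Chekuri and R.~Jain. Approximation algorithms for hop constrained and buy-at-bulk network design via hop constrained oblivious routing. arXiv:2404.16725, 2024.
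\bibitem{CGNS} J.~Chuzhoy, A.~Gupta, J.~Naor, and A.~Sinha. On the approximability of some network design problems. \emph{ACM Trans. Algorithms} 4, 2008.
\bibitem{DS} I.~Dinur and D.~Steurer. Analytical approach to parallel repetition. \emph{STOC}, 2014.
\bibitem{DW} S.~Dreyfus and R.~Wagner. The Steiner problem in graphs. \emph{Networks} 1, 1971.
\bibitem{FRT} J.~Fakcharoenphol, S.~Rao, and K.~Talwar. A tight bound on approximating arbitrary metrics by tree metrics. \emph{J. Comput. Syst. Sci.} 69, 2004.
\bibitem{FZ} A.~Filtser and G.~Zuzic. Trees with benefits: Stochastic hop-constrained Ramsey-type embeddings with logarithmic expected distortion. arXiv:2612.11460, 2026.
\bibitem{GH} I.~Gholami and M.~Hajiaghayi. Nonuniform buy-at-bulk network design: Improved approximation and LP integrality gap. arXiv:2611.06894, 2026. Also listed with the subtitle \emph{Tight approximation and LP integrality gap}.
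\bibitem{GLS} M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.
\bibitem{HHZ} B.~Haeupler, D.~E.~Hershkowitz, and G.~Zuzic. Tree embeddings for hop-constrained network design. \emph{STOC}, 2021.
\bibitem{Hassin} R.~Hassin. Approximation schemes for the restricted shortest path problem. \emph{Math. Oper. Res.} 17, 1992.
\bibitem{HHJK} D.~E.~Hershkowitz, R.~Z.~Huang, R.~Jain, and M.~Korimilli. A little length slack goes a long way in planar length-constrained network design. arXiv:2611.17201, 2026.
\bibitem{KR} P.~Klein and R.~Ravi. A nearly best-possible approximation algorithm for node-weighted Steiner trees. \emph{J. Algorithms} 19, 1995.
\bibitem{LR} D.~Lorenz and D.~Raz. A simple efficient approximation scheme for the restricted shortest path problem. \emph{Oper. Res. Lett.} 28, 2001.
\bibitem{MRSRRH} M.~Marathe, R.~Ravi, R.~Sundaram, S.~S.~Ravi, D.~Rosenkrantz, and H.~Hunt. Bicriteria network design problems. \emph{J. Algorithms} 28, 1998.
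\bibitem{MMP} A.~Meyerson, K.~Munagala, and S.~Plotkin. Cost-distance: Two metric network design. \emph{SIAM J. Comput.} 38, 2008.
\bibitem{TZ} M.~Thorup and U.~Zwick. Approximate distance oracles. \emph{J. ACM} 52, 2005.
\end{thebibliography}

\end{document}
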